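\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem*{maintheo}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\IH}{\mathbb H}
\newcommand{\IR}{\mathbb R}
\newcommand{\IZ}{\mathbb Z}
\DeclareMathOperator{\QI}{QI}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\im}{Im}

\title{Quasi-isometric rigidity for Atiyah--Kodaira surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all quasi-isometries between the fundamental groups of Atiyah--Kodaira surfaces. It follows that these groups are quasi-isometrically rigid and that they fall into infinitely many quasi-isometry classes, indexed by a genus and a ramification order.
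\end{abstract}

\subjclass[2020]{20F65; 14J29, 53C23, 57K20}

\maketitle

\section*{Introduction}
A basic problem of geometric group theory, going back to Gromov, is to classify the groups in a given class up to quasi-isometry and to find all groups that are quasi-isometric to one of them.

For products of two curves of genus at least $2$ this is well understood. The fundamental groups are all quasi-isometric to the bidisk, and every quasi-isometry of the bidisk splits as a product \cite{KLe, KKL}. For non-trivial surface bundles, rigidity was proved by Farb and Mosher when the monodromy is a Schottky group \cite{FM}, and by Dowdall, Durham, Leininger and Sisto when it is a lattice Veech group \cite{DDLS}. In both cases the base group is virtually free. As far as we know, the problem has not been solved for any Kodaira fibration, that is, for any non-isotrivial smooth family of compact curves over a compact curve.

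In this paper we solve it for the classical examples of Kodaira, Atiyah and Hirzebruch \cite{Ko, At, Hi}. Each of them is a finite cover of $\Sigma\times\Sigma$, where $\Sigma$ is a curve of genus $g\geq2$, ramified to some order $n\geq2$ over the diagonal. Its fundamental group therefore has finite index in an orbifold fundamental group $\Gamma_{g,n}$ (see Section \ref{cover}). We write $\QI$ for the group of quasi-isometries modulo bounded distance and $\Mod^\pm$ for the extended mapping class group.

\begin{maintheo}
Let $g,n,g',n'\geq 2$.
\begin{enumerate}
\item The groups $\Gamma_{g,n}$ and $\Gamma_{g',n'}$ are quasi-isometric if and only if $(g,n)=(g',n')$.
\item The natural map $\Aut(\Gamma_{g,n})\to\QI(\Gamma_{g,n})$ is an isomorphism, and there is an exact sequence
\[1\to\Gamma_{g,n}\to\QI(\Gamma_{g,n})\to\Mod^\pm(\Sigma)\times\IZ/2\to1.\]
\item If a finitely generated group is quasi-isometric to $\Gamma_{g,n}$, then a subgroup of finite index maps to $\Gamma_{g,n}$ with finite kernel and with image of finite index.
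\end{enumerate}
\end{maintheo}

In particular the ratio of signature and Euler number can be read off from the large scale geometry (Corollary \ref{aspherical}).

The universal cover $X$ of such a surface is a CAT(0) space, ramified over the bidisk along disjoint graphs of automorphisms. The proof has two steps. In Section \ref{trees} we show that every quasi-isometric embedding of a product of two trivalent trees into $X$ is compatible with the two projections (Theorem \ref{split}). This is the main point, and it depends on the particular geometry of $X$: in other spaces of rank two such embeddings need not preserve flats \cite{FW}. In Section \ref{qi} we deduce that quasi-isometries preserve the two fibrations and act on the curve graph of a punctured fibre, where Ivanov's theorem applies.

The CAT(0) metric is due to Gromov \cite{BGS, Gr}; see also \cite{LP}. The closest earlier work on its geometry is by Stadler \cite{St}, who used product regions and the flats along the branch locus to show that the metric cannot be smoothed. We rely on theorems of Kleiner \cite{Kl} and of Kleiner and Lang \cite{KLa}, and the homological argument in Lemma \ref{frames} is of the kind introduced in \cite{KLe}. The idea of studying a fibre-preserving quasi-isometry through patterns of lines in the fibre comes from \cite{FM, Mo}.

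\section{Preparations}
\subsection{Atiyah--Kodaira surfaces and their universal covers}\label{cover}
Let $\Sigma=\Pi\backslash\IH$ be a compact Riemann surface of genus $g\geq2$ with its hyperbolic metric, and let $\Delta\subset\Sigma\times\Sigma$ be the diagonal.

\begin{defin}
An \emph{Atiyah--Kodaira surface of type $(g,n)$}, where $n\geq2$, is a connected finite cover of $\Sigma\times\Sigma$ which is unramified outside $\Delta$ and has ramification order $n$ along every curve over $\Delta$.
\end{defin}

The original examples are obtained from a curve $C$ with a free involution $\tau$ by ramifying, after an \'etale pullback, along the graphs of $\mathrm{id}$ and $\tau$. They satisfy the definition with $\Sigma=C/\tau$.

The preimage of $\Delta$ in $Y=\IH\times\IH$ is the locally finite disjoint union of the graphs
\[\Delta_\gamma=\{(x,\gamma x)\mid x\in\IH\},\qquad\gamma\in\Pi.\]
These are totally geodesic and negatively curved. Let $q=(p_1,p_2):X\to Y$ be the simply connected cover ramified to order $n$ along all of them, with the induced length metric. A cover ramified along a totally geodesic submanifold of codimension $2$ stays non-positively curved \cite[4.4]{Gr}, so $X$ is a proper CAT(0) space. The group of all lifts of elements of $\Pi\times\Pi$ is
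\[\Gamma=\Gamma_{g,n}=\pi_1(\Sigma\times\Sigma\setminus\Delta)/\langle\!\langle\mu^n\rangle\!\rangle,\]
where $\mu$ is a meridian of $\Delta$. It acts properly and cocompactly on $X$. Every Atiyah--Kodaira surface of type $(g,n)$ over $\Sigma$ is the quotient of $X$ by a torsion-free subgroup of finite index.

The map $q$ is $1$-Lipschitz and preserves lengths. Hence a continuous lift of a convex subset of $Y$ is an isometric embedding. In particular the components of the $q^{-1}(\Delta_\gamma)$, which we call \emph{branch planes}, are convex.

The map $p_1:X\to\IH$ is a topological fibre bundle. Its fibre $F_x$ is the universal cover of the orbifold $\Sigma$ with one cone point of order $n$ at the image of $x$. The kernel $\Lambda$ of the first projection $\Gamma\to\Pi$ is the deck group of $F_x$, so it is a cocompact Fuchsian group. By lifting paths one sees that $F_x$ and $F_{x'}$ have Hausdorff distance $d(x,x')$.

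A \emph{standard map} is a lift to $X$ of $(x,y)\mapsto(\Phi x,\Phi y)$ or of $(x,y)\mapsto(\Phi y,\Phi x)$, where $\Phi$ is a diffeomorphism of $\Sigma$. Standard maps are bi-Lipschitz and normalise $\Gamma$.

\subsection{Asymptotic cones and quasiflats}
We refer to \cite{BH} for the basic theory of CAT(0) spaces. A \emph{line} is a complete geodesic and a \emph{flat} is an isometrically embedded Euclidean plane. A \emph{$(K,C)$-embedding} is a $(K,C)$-quasi-isometric embedding, and $N_D$ denotes the closed $D$-neighbourhood. A constant is \emph{uniform} if it depends only on $K$, $C$ and the spaces involved.

Limits are taken along a fixed non-principal ultrafilter $\omega$, and we use two kinds. If the metric is rescaled we obtain an asymptotic cone $X_\omega$. Otherwise we move the base points into a compact set by elements of $\Gamma$ and obtain a \emph{pointed limit} in $X$ itself.

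Outside a subset of dimension $2$ the space $X$ is locally isometric to $Y$, so it contains no Euclidean $3$-ball. In particular two flats at finite Hausdorff distance coincide, and $X$ has asymptotic rank $2$. Thus the following two results apply.

\begin{theo}[Kleiner {\cite[Theorems A and C]{Kl}}]\label{kleiner}
Every asymptotic cone $X_\omega$ has geometric dimension at most $2$. In particular $H_2(U)\cong H_3(X_\omega,U)=0$ for all open $U\subset X_\omega$. The Tits boundary of $X$ has geometric dimension at most $1$, so its small balls are $\IR$-trees.
\end{theo}

\begin{theo}[Kleiner--Lang \cite{KLa}, structure of quasiflats]\label{KL}
Let $f:\IR^2\to X$ be a quasi-isometric embedding with image $Q$, and let $L$ be the limit set of $Q$ with the Tits metric. Then the Euclidean cone over $L$ is bi-Lipschitz homeomorphic to $\IR^2$. Moreover, for $z\in X$, the intersections of the ball $B(z,r)$ with $Q$ and with the union of the rays from $z$ to $L$ have Hausdorff distance $o(r)$.
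\end{theo}

So if the base point is fixed, the limit $Q_\omega\subset X_\omega$ is the Euclidean cone over $L$. Since $L\times\IR$ is a surface, $L$ is locally a subtree without branch points or end points. Hence $L$ is a closed local geodesic, of length at least $2\pi$. We conclude:
\begin{equation}\label{conical}
\parbox{0.85\textwidth}{Every point of $Q_\omega$ other than the apex has a neighbourhood in $Q_\omega$ which is a convex Euclidean disc. If $L$ has length $2\pi$, this holds for the apex as well.}
\end{equation}

\subsection{Flats and parallel sets}
The flats of $Y$ are the products of two lines. A segment in $Y$ is \emph{horizontal} if its second coordinate is constant and \emph{vertical} if its first coordinate is. Every other segment lies in exactly one flat.

\begin{lem}\label{seams}
Let $Z\subset X$ be isometric to a closed convex subset of $\IR^2$ with non-empty interior. A branch plane which meets the interior of $Z$ does so in a chord, which we call a \emph{seam}. The seams cut $Z$ into pieces which $q$ maps isometrically into one flat of $Y$. Across a seam, $q$ is either an isometry or a fold.
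\end{lem}
\begin{proof}
The intersection of $Z$ with a branch plane over $\Delta_\gamma$ is convex and has no interior. Suppose it is an interior point $z$ of $Z$, or an interval ending at such a point. Its complement in a small disc around $z$ is connected, so $q$ maps this disc isometrically into a flat of $Y$. If this flat is not transverse to $\Delta_\gamma$, the two share a line through $q(z)$, contrary to the choice of $z$. If it is transverse, then a meridian of $\Delta_\gamma$ lifts to a loop, contrary to $n\geq2$.

So the intersections are chords, and they are disjoint and locally finite. On each piece $q$ sends geodesics to geodesics, hence is isometric. The image of a seam lies in a graph and therefore in only one flat of $Y$, which must contain the images of both adjacent pieces.
\end{proof}

We call a geodesic in $X$ \emph{singular} if its image in $Y$ consists of horizontal and vertical segments. A fold along a seam exchanges these two types. Thus in a set $Z$ as above there are exactly four singular directions, and consecutive ones are orthogonal.

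We need two kinds of subsets of $X$. An \emph{axis} is a line $\ell\subset\IH$ which covers a simple closed geodesic.

\begin{defin}
Let $\ell$ be an axis.
\begin{enumerate}
\item If $\Omega$ is a component of $\IH\setminus\Pi\ell$, then $\ell\times\Omega$ is convex and misses all graphs. The closure of one of its lifts is a \emph{horizontal slab}. \emph{Vertical slabs} are defined in the same way from $\Omega\times\ell$. The \emph{rulings} of a slab are its lines in the direction of $\ell$.
\item For $\gamma\in\Pi$ the graphs meet the flat $\ell\times\gamma\ell$ in equidistant parallel lines, which cut it into strips. A \emph{book} is a component of $q^{-1}(\ell\times\gamma\ell)$, and its \emph{pages} are the lifts of the closed strips. There are $2n$ pages at every seam.
\end{enumerate}
\end{defin}

The union $P(h)$ of all lines parallel to a line $h$ is convex and splits as $\IR\times V$. We call $h$ \emph{thick} if $V$ contains infinitely many lines.

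\begin{prop}\label{thick}
Let $h$ be a thick line in $X$.
\begin{enumerate}
\item If $h$ is singular, then $q$ maps $P(h)$ isometrically onto $\ell\times\overline\Omega$ or $\overline\Omega\times\ell$, where $\ell$ is a line and $\Omega$ is a non-empty open convex set disjoint from $\Pi\ell$. We call $h$ horizontal or vertical accordingly.
\item If $h$ is not singular, then $P(h)$ is a book and $h$ is parallel to its seams.
\end{enumerate}
Every book is convex, and is the product of $\IR$ with a $2n$-valent tree.
\end{prop}
\begin{proof}
Two lines $\IR\times\{v\}$ bound a flat strip, so either all of them are singular or none is. If $\IR\times\{v\}$ is not contained in a branch plane, it has a point near which $q$ is an isometry. Hence near $v$ the space $V$ is isometric to a convex subset of $\IH$ in the singular case, and to an interval otherwise.

(i) A singular line is not contained in a branch plane, and $V$ is not an interval. So $V$ is isometric to a closed convex subset of $\IH$ with non-empty interior $V^\circ$. Suppose that $z=(s,v)\in\IR\times V^\circ$ lies on a branch plane over $\Delta_\gamma$. A short segment $\sigma$ of $\IR\times\{v\}$ starting at $z$ maps, say, into a horizontal line $\ell\times\{y\}$. For each segment $J\subset V$ with midpoint $v$, the strip $\IR\times J$ has a seam through $z$, so by Lemma \ref{seams} it maps into $\ell\times\gamma\ell$. These strips fill a $3$-dimensional set, while $q$ is an isometry near an interior point of $\sigma$. This is absurd.

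Thus the convex set $\IR\times V^\circ$ misses the branch planes, and $q$ is isometric on it and on its closure. The image of $\IR\times V^\circ$ is a union of parallel horizontal or vertical lines and misses all graphs, which gives (i).

(ii) The lines $\IR\times\{v\}$ which lie in branch planes form a discrete set. Such a line maps to $\{(x,\gamma x)\mid x\in\ell\}$ for some $\ell$ and $\gamma$, and every strip starting from it maps into $\ell\times\gamma\ell$. So $V$ is a tree which branches only at these points, with valence at most $2n$.

Since $V$ contains infinitely many lines, there are two consecutive such points. They bound a strip whose image lies in $\ell\times\gamma\ell$ between two graphs $\Delta_\gamma$ and $\Delta_{\gamma'}$, and whose interior misses all branch planes. The element $\gamma^{-1}\gamma'\neq1$ preserves $\ell$, so $\ell$ covers a closed geodesic. The translates of the image of the strip under the stabiliser of $\ell$ cover $\ell\times\gamma\ell$. Hence no graph meets this flat in a single point, which means that $\ell$ is an axis. The book through our strip consists of lines parallel to $h$ and has valence $2n$ at each seam, so it is all of $P(h)$.

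For the last claim, apply the description of $V$ to a seam of the given book.
\end{proof}

The complex orientation of the normal bundle of a branch plane orders the pages at each seam cyclically. We call a path in the tree of a book \emph{peripheral} if at every vertex it leaves by the successor of the edge through which it entered, or if at every vertex it leaves by the predecessor. Only countably many ends of the tree are represented by peripheral rays.

\begin{lem}\label{peripheral}
\begin{enumerate}
\item A flat in a book which contains a thick singular line corresponds to a peripheral line of the tree.
\item Every boundary flat of a horizontal slab is a boundary flat of a vertical slab, and conversely.
\end{enumerate}
\end{lem}
\begin{proof}
Identify each factor of $Y$ with a horizontal strip in $\mathbb C$, in such a way that the flat $\ell\times\gamma\ell$ in question is $\{\im w_1=\im w_2=0\}$. The graphs which meet it are $\{w_2-w_1=k\tau\}$, $k\in\IZ$, for some $\tau>0$.

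(i) Suppose the thick line $h$ is horizontal. Our flat lies in $P(h)$, which is a lift of $\ell\times\overline\Omega$, and $\im w_2$ has constant sign on $\Omega$. We can pass from one page of the flat to the next inside $P(h)$. In doing so the normal coordinate $w_2-w_1-k\tau$ turns through the angle $\pi$, in a sense which does not depend on $k$. The vertical case is the same.

(ii) A simple closed geodesic has an embedded collar. So for small $\eta\neq0$ the surfaces $\{\im w_1=-t\eta,\ \im w_2=(1-t)\eta\}$, $0\leq t\leq1$, miss all graphs. Lift this homotopy, starting in the given slab next to the given flat. It ends in a vertical slab, which thus has a boundary flat at finite distance from the given one. The two flats coincide.
\end{proof}

\section{Quasi-isometric embeddings of a product of trees}\label{trees}
\subsection{Quasiflats near infinity}
We first show that, far out, every quasiflat looks locally like a flat.

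The \emph{defect} of a geodesic $m$-gon is $(m-2)\pi$ minus the sum of its Alexandrov angles. It is non-negative, and a triangle of defect $0$ bounds a Euclidean triangle. If a polygon is cut along a geodesic between two of its points, the triangle inequality for angles shows that neither piece has larger defect. Since angles are upper semicontinuous, a non-degenerate limit of triangles whose defects tend to $0$ has defect $0$.

Let $Q$ be the image of a $(K,C)$-embedding $\IR^2\to X$ and let $z\in Q$. An \emph{$(\epsilon,r)$-frame at $z$} is a geodesic triangle with the following properties: its sides lie in $N_{\epsilon r}(Q)$, their lengths differ from $r$ by at most $\epsilon r$, and the distances from $z$ to its vertices differ from $r/\sqrt3$ by at most $\epsilon r$.

\begin{lem}\label{frames}
For every $\epsilon>0$ which is small in terms of $K$ there are $\delta,r_0>0$, depending only on $\epsilon,K,C$ and $X$, with the following property. If $r\geq r_0$, then every $(2\epsilon,r)$-frame at $z$ of defect at most $\delta$ can be cut down to an $(\epsilon,r/10)$-frame at $z$.
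\end{lem}
\begin{proof}
Otherwise take counterexamples with $\delta_k\to0$ and $r_k\to\infty$ and rescale by $1/r_k$. In $X_\omega$ we obtain a $K$-bi-Lipschitz plane $Q_\omega$, a point $z\in Q_\omega$, and a solid Euclidean triangle $A$ with $\partial A\subset N_{2\epsilon}(Q_\omega)$. The triangle is almost equilateral of side $1$. By the convexity of $d(z,\cdot)^2$, the distance from $z$ to its barycentre $o$ is $O(\sqrt\epsilon)$. Here and below the implied constants depend only on $K$.

Subdivide $\partial A$ into arcs of length at most $\epsilon$, move their end points into $Q_\omega$, and join them by short paths in $Q_\omega$. Since balls are contractible, $\partial A$ is homotopic to the resulting loop within distance $O(\epsilon)$ of $\partial A$. The triangle $A$, this homotopy and a filling of the loop in $Q_\omega$ form a $2$-cycle.

Let $B\subset A$ be the closed disc of radius $1/5$ about $o$. We claim that $B\subset Q_\omega$. If $w\in B\setminus Q_\omega$, then a small disc in $A$ around $w$ misses the homotopy and the filling. Collapsing the rest of the support of the cycle gives a map to $S^2$, which has degree $\pm1$ on the cycle and extends to an open neighbourhood. This contradicts Theorem \ref{kleiner}.

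By invariance of domain the interior of $B$ is open in $Q_\omega$. There is a path in $Q_\omega$ of length $O(\sqrt\epsilon)$ from $o$ to $z$. It cannot reach $\partial B$, so it stays in $B$. Hence $B$ contains an equilateral triangle of side $1/10$ centred at $z$. This triangle is obtained from $A$ by three cuts. Approximating them, we find an $(\epsilon,r_k/10)$-frame for $\omega$-almost all $k$, a contradiction.
\end{proof}

The second part of the next statement is a form of a theorem of Lang and Schroeder \cite{LS}.

\begin{prop}\label{locflat}
There is a uniform constant $D$ such that every $(K,C)$-embedding $f:\IR^2\to X$ has the following properties.
\begin{enumerate}
\item For each $R$, and all $w$ outside a bounded set depending on $f$ and $R$, the set $f(B(w,R))$ lies in the $D$-neighbourhood of a flat.
\item If the limit set of $f$ has length $2\pi$, then $f(\IR^2)$ lies in the $D$-neighbourhood of a flat.
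\end{enumerate}
\end{prop}
\begin{proof}
In case (i) let $w_k$ be any sequence with $r_k=|w_k|\to\infty$. In case (ii) let $w_k=0$ and $r_k=k$. Put $z_k=f(w_k)$. It suffices to show that the image $Q_\infty$ of a pointed limit of the maps $f(w_k+\cdot)$ lies in the $r_0$-neighbourhood of a flat, where $\epsilon$ and $r_0$ are fixed as in Lemma \ref{frames}.

Rescale by $1/r_k$. By \eqref{conical} the limit of $z_k$ is the centre of a convex Euclidean disc in $Q_\omega$. Take a small square in this disc with the same centre and prolong two opposite sides a little at both ends. Approximate the two prolonged sides by geodesics of $X$, and approximate the vertices by points on these geodesics. At each vertex the inner angle and the adjacent outer angle have sum at least $\pi$, and each has limit at most $\pi/2$. So the defects of these quadrilaterals tend to $0$. By cutting them we get $(\epsilon,\kappa r_k)$-frames at $z_k$, for some $\kappa>0$, whose defects tend to $0$.

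Fix $\rho\geq r_0$ and apply Lemma \ref{frames} repeatedly until the size lies in $[\rho,10\rho]$. In the pointed limit we obtain a frame for $Q_\infty$ at $z=\lim z_k$ of defect $0$. It bounds a Euclidean triangle $A_\rho$. With $2\epsilon$ in place of $\epsilon$, it is a frame at every $z'\in Q_\infty$ with $d(z,z')\leq\epsilon\rho$. Cut it down around $z'$ until its size is less than $r_0$. All cuts stay in $A_\rho$, so $d(z',A_\rho)\leq r_0$.

The point $z$ is within $O(\sqrt\epsilon)\rho$ of the barycentre of $A_\rho$. Hence for $\rho\to\infty$ the $A_\rho$ subconverge to a flat, and this flat has the required property.
\end{proof}

A quasi-isometric embedding $\IR^2\to\IR^2$ is coarsely surjective with uniform constants. So a quasiflat which lies in a uniform neighbourhood of a flat is at uniform Hausdorff distance from it.

\subsection{Embeddings which preserve many flats}
Let $T$ be the trivalent tree. Fix an end of $T$ and call a line \emph{rising} if it issues from this end. A \emph{rising flat} of $T\times T$ is a product of two rising lines.

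\begin{prop}\label{rising}
Let $\psi:T\times T\to X$ be a $(K,C)$-embedding which maps every rising flat into the $D$-neighbourhood of a flat. Then the following holds, with constants depending only on $K,C,D$ and $X$.
\begin{enumerate}
\item For every rising line $c$ and every $t\in T$, each of $\psi(c\times\{t\})$ and $\psi(\{t\}\times c)$ is at bounded Hausdorff distance from a thick singular line.
\item The map $q$ is isometric on the flats near the images of rising flats.
\item Possibly after exchanging the two trees, $q\psi$ is at bounded distance from a product of two quasi-isometric embeddings $T\to\IH$.
\end{enumerate}
\end{prop}
\begin{proof}
The hypothesis is preserved if we recentre $\psi$ by automorphisms of $T$ fixing the end and take a pointed limit. Let $c\times c'$ be a rising flat and let $E$ be the flat near its image.

\emph{Step 1: lines map near convex curves.} For a vertex $t\in c'$ let $c''$ be a rising line which leaves $c'$ at $t$, and let $E''$ be the flat belonging to $c\times c''$. For a suitable uniform $D_1$ the closed convex set $Z=E\cap N_{D_1}(E'')$ is at uniform Hausdorff distance from $\psi(c\times c'_{\leq t})$, and every point of $E\setminus Z$ is uniformly close to $\psi(c\times c'_{\geq t})$. Hence $\partial Z$ is a convex curve at uniform Hausdorff distance from $\psi(c\times\{t\})$.

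The two ends of this curve have limit directions $u^-,u^+$ in $E$, which bound the recession cone of $Z$. In the same way the lower and upper end of $c'$ give directions $v^-,v^+$. The four directions are distinct because $\psi$ is a quasi-isometric embedding.

\emph{Step 2: limits along an end.} Move the base point to infinity along an end of $c\times\{t\}$ and take a pointed limit $\psi_\infty$. We keep the names $c$ and $t$. The sets $Z$ converge to a half-plane, whose boundary $h$ is at finite distance from $\psi_\infty(c\times\{t\})$. For every rising line $c''$ the flat near $\psi_\infty(c\times c'')$ then contains a line parallel to $h$. So $h$ is thick. Angles with the singular directions are preserved in the limit, so $h$ is singular if and only if the corresponding direction $u^\pm$ is.

\emph{Step 3: the four directions are singular.} Suppose that $h$ is not singular. By Proposition \ref{thick} its parallel set is a book $\IR\times V$. A convex curve at finite distance from a line is a line. So by Step 1 all sets $\psi_\infty(c\times\{t'\})$ are uniformly close to parallels of $h$, and we get a quasi-isometric embedding $T\to V$. Thus the rising lines $c''$ give lines $\lambda\subset V$ with uncountably many different upper ends.

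Fix $c''$ and apply Step 2 to $\psi_\infty$ along the upper end of $c''$. The flats $\IR\times\lambda$ converge to a flat in a book. This flat contains a thick line $h_1$ which is not parallel to its seams. If $h_1$ were not singular, the flat would lie in the book $P(h_1)$ and would also have seams parallel to $h_1$. This is impossible because seams are disjoint. So $h_1$ is singular, and by Lemma \ref{peripheral} the limit of $\lambda$ is peripheral.

This applies to every sequence of base points tending to the upper end of $\lambda$. Hence $\lambda$ is eventually peripheral. But only countably many ends of $V$ have this property, a contradiction. So $u^\pm$ are singular, and by symmetry so are $v^\pm$.

\emph{Step 4: conclusion.} The direction $v^-$ lies in the recession cone of $Z$ and is different from $u^\pm$. As all three are singular, the cone has angle at least $\pi$, so $Z$ is a half-plane. Its boundary $h$ is singular, and it is thick as in Step 2. This proves (i). Since $E\subset P(h)$, Proposition \ref{thick} gives (ii).

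Any two rising lines share a ray. So we may assume that all lines $c\times\{t\}$ with $c$ rising map near horizontal lines. Then by (ii) the lines $\{s\}\times c$ map near vertical ones. Any two points of $T$ lie on rising lines which meet. Therefore $p_2\psi(s,t)$ is independent of $s$, and $p_1\psi(s,t)$ is independent of $t$, up to a uniform error. Finally $\psi(c\times T)$ is uniformly close to a subset of $P(h)$, where $q$ is isometric. So $p_2\psi(s,\cdot)$ is a uniform quasi-isometric embedding, and likewise $p_1\psi(\cdot,t)$.
\end{proof}

\subsection{The general case}
A Baire category argument now removes the hypothesis on flats.

\begin{theo}\label{split}
Let $\psi:T\times T\to X$ be any $(K,C)$-embedding. Then the conclusions of Proposition \ref{rising} hold for all lines and all flats of $T\times T$, with uniform constants.
\end{theo}
\begin{proof}
Let $D$ be as in Proposition \ref{locflat}, and call a subset of $T\times T$ \emph{good} if its image lies in the $D$-neighbourhood of a flat. We show that all flats are good. The theorem then follows from Proposition \ref{rising}, because any given line can be made rising by an automorphism of $T$.

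The flats $c\times c'$ form a locally compact space. A basis of its topology is given by the sets of flats containing a fixed rectangle. For integers $R,m$ let $\mathcal A_{R,m}$ be the set of flats in which every square of side $2R$, centred at a vertex at distance at least $m$ from a fixed origin, is good. This set is closed, and for fixed $R$ the $\mathcal A_{R,m}$ cover the space by Proposition \ref{locflat}(i). By Baire's theorem, the flats $F$ which for each $R$ lie in the interior of some $\mathcal A_{R,m}$ are dense. A limit of good flats is good, so it suffices to treat such an $F$.

Choose coordinates $(s,t)$ on $F$ and consider the quadrant $s,t\geq0$. Let $(s_k,t_k)$ be vertices with $s_k,t_k\to\infty$. Recentre at these points so that the negative ends of the two coordinate lines become the distinguished end, and let $\psi_\infty$ be a pointed limit. Fix a square in a rising flat. For large $k$ the corresponding square near $(s_k,t_k)$ is far from the origin and lies in a flat which contains any prescribed rectangle of $F$. By the choice of $F$ it is good. Hence Proposition \ref{rising} applies to $\psi_\infty$.

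Since the sequence was arbitrary, there is a uniform $D_2$ with the following property. For each $R$, on every square of side $R$ in $F$ whose coordinates are large enough,
\begin{itemize}
\item distances between image points under $\psi$ and under $q\psi$ differ by at most $D_2$;
\item $q\psi$ is within $D_2$ of a product of two uniform quasi-geodesics, in one of the two possible orders.
\end{itemize}
For large $R$ the order is the same on neighbouring squares. So we may assume that $p_1\psi$ always varies with $s$, and $p_2\psi$ with $t$.

Consider a segment of length $l\geq R$ in the $s$-direction in this region. Under $p_1\psi$ it is a local quasi-geodesic in $\IH$, hence a uniform quasi-geodesic. Divide it into steps of length about $R$ and add up the errors. We find that $p_2\psi$ moves by $O(l/R)$, and that the distances between the end points under $\psi$ and under $p_1\psi$ differ by $O(l/R)$.

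Now pass to the asymptotic cone with fixed base point. Since $R$ is arbitrary, on the open quadrant we have
\[q_\omega\psi_\omega(s,t)=(a(s),b(t)),\]
where $a$ and $b$ are bi-Lipschitz parametrisations of rays. Moreover $q_\omega$ preserves the distance between the images of two points with a common coordinate. So the corners of a coordinate rectangle map to a quadrilateral in $X_\omega$ with sides $\alpha,\beta,\alpha,\beta$. Both its diagonals are at least $\sqrt{\alpha^2+\beta^2}$, because $q_\omega$ is $1$-Lipschitz. In a CAT(0) space the sum of the squares of the diagonals is at most the sum of the squares of the sides, so equality holds.

Thus the image of the quadrant in $X_\omega$ is a right-angled Euclidean quadrant. The same holds for the other three quadrants of $F$. So the limit set of $\psi(F)$ has length $2\pi$, and $F$ is good by Proposition \ref{locflat}(ii).
\end{proof}

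\section{Quasi-isometries and the structure of $\QI(\Gamma)$}\label{qi}
Let $X'$ be the space belonging to a surface $\Sigma'=\Pi'\backslash\IH$ of genus $g'$ and to the order $n'$, and let $\phi:X\to X'$ be a $(K,C)$-quasi-isometry. In this section uniform constants may also depend on a fixed finite set of simple closed geodesics.

\subsection{The two fibrations are preserved}
Let $W_1,W_2\subset\Sigma$ be disjoint connected open subsurfaces with geodesic boundary, and let $\tilde W_i\subset\IH$ be a component of the preimage of $W_i$. The product $\tilde W_1\times\tilde W_2$ is convex and misses all graphs. We call the closure of one of its lifts a \emph{block}. Each $\tilde W_i$ is quasi-isometric to $T$, so Theorem \ref{split} applies to the restriction of $\phi$ to a block.

\begin{lem}\label{slab}
For every slab $S$ there is a thick singular line $h_S\subset X'$ such that $\phi$ maps each ruling of $S$ uniformly close to a line parallel to $h_S$.
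\end{lem}
\begin{proof}
Let $S$ lie over $\ell\times\overline\Omega$, where $\ell$ covers $\alpha$. Choose a pants decomposition containing $\alpha$. There is a pair of pants $W_1$ adjacent to $\alpha$ and a different one $W_2$ contained in the image of $\Omega$. Every ruling of $S$ is then uniformly close to a ruling which lies in a block for $(W_1,W_2)$, and Theorem \ref{split} applies. The resulting lines are at finite distance from each other, hence parallel.
\end{proof}

\begin{lem}\label{type}
After composing $\phi$ with a standard map, $h_S$ is horizontal for every horizontal slab and vertical for every vertical slab.
\end{lem}
\begin{proof}
Call a horizontal slab $S$ and a vertical slab $S_1$ \emph{adjacent} if they contain a common flat. Then $h_S$ and $h_{S_1}$ have different types. Indeed, if both were horizontal, $q\phi$ would map the common flat into a neighbourhood of a line, whereas $q\phi$ is a quasi-isometric embedding on $S$ by Proposition \ref{thick}. So it suffices to show that the adjacency graph of all slabs is connected.

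Choose simple closed geodesics $\alpha_1,\alpha_2$ meeting once, at $x$, and $\beta_1,\beta_2$ meeting once, at $y$, with $\alpha_i\cap\beta_j=\emptyset$. Through a point of $X$ over $(x,y)$ there pass horizontal slabs over the $\alpha_i$ and vertical slabs over the $\beta_j$. These four slabs lie in one component $\mathcal C$ of the graph.

The stabiliser of the slab over $\alpha_i$ contains the image of $\pi_1(\{x\}\times(\Sigma\setminus\alpha_i))$. Since $\Sigma\setminus(\alpha_1\cup\alpha_2)$ is connected, these two groups generate $\pi_1(\{x\}\times(\Sigma\setminus\{x\}))$. In the same way the other two stabilisers generate a group containing the image of $\pi_1((\Sigma\setminus\{y\})\times\{y\})$. Together these generate $\Gamma$, so $\Gamma$ preserves $\mathcal C$.

If $\alpha$ is non-separating, then $\Gamma$ is transitive on the horizontal slabs over $\alpha$, and also on the vertical ones. If $\beta$ is disjoint from $\alpha$, some horizontal slab over $\alpha$ is adjacent to a vertical slab over $\beta$. The disjointness graph of non-separating curves is connected and contains triangles, so $\mathcal C$ contains all slabs over non-separating curves. Every other slab is adjacent to one of these.
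\end{proof}

From now on we assume that $\phi$ is normalised in this way.

\begin{prop}\label{fibres}
The map $q\phi$ is at uniform distance from $(a\times b)\circ q$ for uniform quasi-isometries $a,b$ of $\IH$.
\end{prop}
\begin{proof}
Let $\ell$ be an axis and $S$ a horizontal slab over it. Then $p_1\phi(S)$ is uniformly close to the line $p_1(h_S)$. Let $E$ be a boundary flat of $S$. By Lemma \ref{peripheral}(ii) the map $p_1\phi$ is uniformly bounded along each vertical line of $E$. A seam of $E$ meets all these lines, so its image under $p_1\phi$ is at finite Hausdorff distance from $p_1(h_S)$.

Hence $p_1(h_S)$ is the same for two slabs over $\ell$ which share a page. The slabs over $\ell$ cover $p_1^{-1}(\ell)$. Any two of them are joined by a chain in which consecutive slabs share a page, as one sees by following a general path in a fibre. So $p_1\phi$ maps all of $p_1^{-1}(\ell)$ uniformly close to a single line $\ell'$.

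Now let $\ell_1,\ell_2$ be lifts of $\alpha_1,\alpha_2$ which cross at $x\in\IH$. Take for $W_1$ the one-holed torus containing $\alpha_1\cup\alpha_2$ and for $W_2$ its complement. There is a block which contains horizontal lines over both $\ell_1$ and $\ell_2$. By Theorem \ref{split}, uniform neighbourhoods of $\ell_1'$ and $\ell_2'$ meet in a set of uniformly bounded diameter. This set contains $p_1\phi(F_x)$.

The crossing points are coarsely dense in $\IH$, so $p_1\phi$ is uniformly close to $a\circ p_1$ for a coarsely Lipschitz map $a$. The second projection is treated in the same way. Applying the result to a coarse inverse of $\phi$, we see that $a$ and $b$ are quasi-isometries.
\end{proof}

\begin{prop}\label{slabs}
The map $\phi$ sends every slab to within finite Hausdorff distance of a slab of the same type, and this is a bijection between the slabs of $X$ and of $X'$.
\end{prop}
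\begin{proof}
We first show that $a$ maps each axis $\ell$ near an axis. Take a book over $\ell\times\ell$ and two horizontal slabs on the two sides of one of its pages. Their boundary flats in the book are peripheral in opposite senses. As $2n\geq4$, they share only that page, so their coarse intersection is a neighbourhood of a seam $d$.

By Lemma \ref{slab} and Propositions \ref{thick} and \ref{fibres}, every boundary flat of a slab is mapped near a flat. So $\phi(d)$ is at finite distance from an intersection of two convex sets, and hence from a line $d'$. The book contains infinitely many boundary flats of slabs, so $d'$ is thick. Both projections are unbounded on $d'$. By Proposition \ref{thick} it is therefore parallel to the seams of a book, and $p_1(d')$ is an axis at finite distance from $a(\ell)$.

Thus $p_1(h_S)$ is an axis for each horizontal slab $S$. By Proposition \ref{thick}(i) the set $P(h_S)$ is contained in a slab, and so is equal to it. The same holds for vertical slabs and for the coarse inverse of $\phi$, which proves the claim.
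\end{proof}

\subsection{The action on curves in the fibre}
Fix $x_0\in\IH$ with image $\bar x_0\in\Sigma$. By a \emph{curve} we now mean an isotopy class of essential simple closed curves in $\Sigma\setminus\{\bar x_0\}$. Choose a hyperbolic orbifold metric with a single cone point of order $n$ at $\bar x_0$. Every curve has a unique geodesic representative. These representatives avoid the cone point and meet minimally. (For $n=2$ the only exceptions would be curves around a disc with two cone points.) A \emph{lift} of a curve is a lift of its geodesic to $F_{x_0}$. It is determined by its end points in the circle $\partial\Lambda$. We use the same notation with primes for $X'$.

Dragging the marked point along a path identifies any fibre $F_x$ with $F_{x_0}$, equivariantly and with bounded displacement. The fibres are coarsely embedded in $X$. So by Proposition \ref{fibres} the map $\phi$ induces a quasi-isometry $F_{x_0}\to F'_{x_0'}$, and hence a homeomorphism
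\[\partial\phi:\partial\Lambda\to\partial\Lambda'.\]

\begin{lem}\label{curves}
The map $\partial\phi$ sends the set of lifts of each curve onto the set of lifts of a curve, and this defines an isomorphism of curve graphs.
\end{lem}
\begin{proof}
A ruling $\{x\}\times\ell$ in the interior of a vertical slab covers a simple closed curve which misses the marked point. So it determines a lift of a curve, and this lift does not depend on the ruling (compare \cite{KLS}). Every lift arises in this way, because a curve can be isotoped to a geodesic of $\Sigma$ if the marked point is dragged along. Rulings with the same end points are parallel, and a slab is the parallel set of its rulings. So we have a $\Lambda$-equivariant bijection between vertical slabs and lifts of curves.

Two vertical slabs are in the same $\Lambda$-orbit if and only if they have the same first projection $\overline\Omega$. Different sets $\overline\Omega$ are at infinite Hausdorff distance. By Propositions \ref{fibres} and \ref{slabs}, the map $\partial\phi$ therefore sends orbits of lifts onto orbits of lifts, and does so bijectively. Finally, two curves are disjoint if and only if no two of their lifts have linked end points.
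\end{proof}

The largest complete subgraph of the curve graph has $3g-2$ vertices, so $g=g'$. By Ivanov's theorem \cite{Iv, Lu}, the extended mapping class group of a once-punctured surface of genus at least $2$ maps isomorphically onto the automorphism group of its curve graph. So our isomorphism is induced by a diffeomorphism $\Phi:(\Sigma,\bar x_0)\to(\Sigma',\bar x_0')$. Compose $\phi$ with a lift of $\Phi^{-1}\times\Phi^{-1}$ which sends $F'_{x_0'}$ to the fibre over $x_0$. We may then assume that $\Sigma'=\Sigma$ and that $\partial\phi$ fixes every curve.

\begin{lem}\label{inner}
If $\partial\phi$ fixes every curve, then $n=n'$ and $\partial\phi$ is induced by an element of $\Lambda$.
\end{lem}
\begin{proof}
Let $\delta_1,\dots,\delta_{2g}$ be a chain of curves: consecutive ones meet once and the others are disjoint. The complement of their union is a disc containing $\bar x_0$. So their lifts cut $F_{x_0}$ into polygons with $4(2g-1)n$ sides. Label each edge by the index of its curve.

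The lifts which cross a given lift are pairwise disjoint. Hence the order of the crossings can be read off from the end points, and so can the cyclic order of the edges at each vertex. Thus $\partial\phi$ induces an isomorphism of labelled tilings. Counting sides gives $n=n'$.

The group $\Lambda$ is transitive on the vertices over $\delta_1\cap\delta_2$. An automorphism of the labelled tiling which fixes such a vertex is determined by its action on the four edges there, and there are four possibilities. All four are realised by the symmetries of the chain, which reverse none, all, the odd or the even $\delta_i$. These symmetries extend over the disc, fixing $\bar x_0$. The end points of the lifts are dense in $\partial\Lambda$, so $\partial\phi$ is induced by a lift of a homeomorphism of $(\Sigma,\bar x_0)$. This homeomorphism fixes every curve, so it is isotopic to the identity.
\end{proof}

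\begin{lem}\label{bounded}
If $X'=X$ and $\partial\phi$ is the identity, then $\phi$ is at uniform distance from the identity.
\end{lem}
\begin{proof}
Every vertical slab is mapped near itself, so $a$ preserves the limit set of each region $\Omega$. Every open arc of $\partial\IH$ contains such a limit set. Hence $a$ is the identity on $\partial\IH$, and so is uniformly close to the identity.

Therefore $\phi$ induces a uniform quasi-isometry of each fibre $F_x$, $x\in\Pi x_0$, which is the identity on its boundary. These fibres are mutually isometric and quasi-isometric to $\IH$, so $\phi$ moves their points by a uniformly bounded amount. Their union is coarsely dense in $X$.
\end{proof}

\subsection{Rigidity}
Taken together, these statements give the geometric form of our result.

\begin{theo}\label{geometric}
If there is a quasi-isometry $X\to X'$, then $(g,n)=(g',n')$. Every quasi-isometry of $X$ is at finite distance from a standard map. A $(K,C)$-quasi-isometry of $X$ at finite distance from the identity is at uniform distance from it.
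\end{theo}
\begin{proof}
The first two claims follow from Lemmas \ref{type}, \ref{curves}, \ref{inner} and \ref{bounded}, because we have only composed $\phi$ with standard maps. A quasi-isometry at finite distance from the identity is already normalised and has $\partial\phi=\mathrm{id}$, so the last claim is Lemma \ref{bounded}.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Since $\Gamma$ is quasi-isometric to $X$, part (i) is contained in Theorem \ref{geometric}.

(ii) The class of a standard map in $\QI(X)$ determines whether it exchanges the factors. It also determines the induced maps of $\partial\IH$, and hence the mapping class of $\Phi$. This gives a surjection $\QI(X)\to\Mod^\pm(\Sigma)\times\IZ/2$. By lifting isotopies we see that its kernel is the image of $\Gamma$. An element of $\Gamma$ with bounded displacement acts trivially on $\partial\IH$, so it lies in $\Lambda$. It also acts trivially on $\partial\Lambda$, so it is trivial. This gives the exact sequence.

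Standard maps normalise $\Gamma$, so $\Aut(\Gamma)\to\QI(\Gamma)$ is surjective. It is injective because an automorphism is recovered as conjugation by its image on the subgroup $\Gamma\subset\QI(\Gamma)$.

(iii) A finitely generated group $G$ quasi-isometric to $\Gamma$ has a proper cobounded quasi-action on $X$ by $(K,C)$-quasi-isometries $\phi_u$, $u\in G$. This gives a homomorphism $\rho:G\to\QI(X)$. By Proposition \ref{fibres} the induced quasi-isometries of $\IH$ are uniform. So the mapping classes associated with the $\rho(u)$ change the lengths of closed geodesics by a bounded factor, and there are only finitely many of them. Thus $G_0=\rho^{-1}(\Gamma)$ has finite index in $G$.

For $u\in G_0$ the map $\phi_u$ is at uniform distance from the isometry $\rho(u)$, by Theorem \ref{geometric}. So $G_0$ acts properly and cocompactly on $X$ through $\rho$. Hence $\rho:G_0\to\Gamma$ has finite kernel and image of finite index.
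\end{proof}

For manifolds we obtain the following consequence.

\begin{cor}\label{aspherical}
Let $M$ be a closed oriented aspherical manifold whose fundamental group is quasi-isometric to that of an Atiyah--Kodaira surface $S$ of type $(g,n)$. Then a finite cover of $M$ is homotopy equivalent to a finite \'etale cover of $S$. The signature and the Euler number of $M$ satisfy
\[\frac{|\sigma(M)|}{e(M)}=\frac{1-n^{-2}}{3\,(2g-1-n^{-1})}.\]
\end{cor}
\begin{proof}
The group $\pi_1(M)$ is torsion-free, so by part (iii) it is commensurable with $\pi_1(S)$. Both manifolds are aspherical, which gives the first claim. If $S\to\Sigma\times\Sigma$ has degree $N$, then $e(S)=N(2g-2)(2g-1-n^{-1})$ by the Hurwitz formula, and $3\sigma(S)=N(2g-2)(1-n^{-2})$ by \cite{Hi}.
\end{proof}

\begin{rem}
The quasi-isometry class is a strictly finer invariant than this ratio: the types $(12,2)$ and $(14,3)$ both give $1/90$.

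Our proof uses that the branch locus in the bidisk consists of the graphs of a whole surface group. Catanese and Rollenske \cite{CR} construct double Kodaira fibrations from disjoint graphs of automorphisms which need not form a group, and these are not covered here. Are their fundamental groups also quasi-isometrically rigid?
\end{rem}

\begin{thebibliography}{DDLS}
\bibitem[At]{At} M.~F. Atiyah, \emph{The signature of fibre-bundles}, in: Global Analysis, Univ. Tokyo Press, 1969, 73--84.
\bibitem[BGS]{BGS} W. Ballmann, M. Gromov, V. Schroeder, \emph{Manifolds of nonpositive curvature}, Birkh\"auser, 1985.
\bibitem[BH]{BH} M. Bridson, A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.
\bibitem[CR]{CR} F. Catanese, S. Rollenske, \emph{Double Kodaira fibrations}, J. Reine Angew. Math. 628 (2009).
\bibitem[DDLS]{DDLS} S. Dowdall, M. Durham, C. Leininger, A. Sisto, \emph{Extensions of Veech groups II: hierarchical hyperbolicity and quasi-isometric rigidity}, Comment. Math. Helv. 99 (2024).
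\bibitem[FM]{FM} B. Farb, L. Mosher, \emph{The geometry of surface-by-free groups}, Geom. Funct. Anal. 12 (2002).
\bibitem[FW]{FW} D. Fisher, K. Whyte, \emph{Quasi-isometric embeddings of symmetric spaces}, Geom. Topol. 22 (2018).
\bibitem[Gr]{Gr} M. Gromov, \emph{Hyperbolic groups}, in: Essays in group theory, Springer, 1987, 75--263.
\bibitem[Hi]{Hi} F. Hirzebruch, \emph{The signature of ramified coverings}, in: Global Analysis, Univ. Tokyo Press, 1969, 253--265.
\bibitem[Iv]{Iv} N.~V. Ivanov, \emph{Automorphisms of complexes of curves and of Teichm\"uller spaces}, Internat. Math. Res. Notices (1997), no.~14.
\bibitem[KKL]{KKL} M. Kapovich, B. Kleiner, B. Leeb, \emph{Quasi-isometries and the de Rham decomposition}, Topology 37 (1998).
\bibitem[KLS]{KLS} A. Kent, C. Leininger, S. Schleimer, \emph{Trees and mapping class groups}, J. Reine Angew. Math. 637 (2009).
\bibitem[Kl]{Kl} B. Kleiner, \emph{The local structure of length spaces with curvature bounded above}, Math. Z. 231 (1999).
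\bibitem[KLa]{KLa} B. Kleiner, U. Lang, \emph{Higher rank hyperbolicity}, Invent. Math. 221 (2020).
\bibitem[KLe]{KLe} B. Kleiner, B. Leeb, \emph{Rigidity of quasi-isometries for symmetric spaces and Euclidean buildings}, Publ. Math. IH\'ES 86 (1997).
\bibitem[Ko]{Ko} K. Kodaira, \emph{A certain type of irregular algebraic surfaces}, J. Analyse Math. 19 (1967).
\bibitem[LS]{LS} U. Lang, V. Schroeder, \emph{Quasiflats in Hadamard spaces}, Ann. Sci. \'Ecole Norm. Sup. 30 (1997).
\bibitem[LP]{LP} C. Llosa Isenrich, P. Py, \emph{Mapping class groups, multiple Kodaira fibrations, and CAT(0) spaces}, Math. Ann. 380 (2021).
\bibitem[Lu]{Lu} F. Luo, \emph{Automorphisms of the complex of curves}, Topology 39 (2000).
\bibitem[Mo]{Mo} L. Mosher, \emph{Homology and dynamics in quasi-isometric rigidity of once-punctured mapping class groups}, in: Geometric and cohomological methods in group theory, Cambridge Univ. Press, 2009.
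\bibitem[St]{St} S. Stadler, \emph{An obstruction to the smoothability of singular nonpositively curved metrics on 4-manifolds by patterns of incompressible tori}, Geom. Funct. Anal. 25 (2015).
\end{thebibliography}

\end{document}
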